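\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cG}{\mathcal G}
\newcommand{\fB}{\mathfrak B}\newcommand{\fD}{\mathfrak D}
\newcommand{\fS}{\mathfrak S}\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}\newcommand{\lam}{\lambda}
\newcommand{\ad}{\operatorname{ad}}\newcommand{\Bun}{\operatorname{Bun}}

\begin{document}
\title[Instanton counting on rational surfaces]{Instanton counting on rational surfaces: Donaldson invariants for all simple groups and paths in the affine Weyl chamber}
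\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple simply connected complex group. Consider the projective plane or a Hirzebruch surface $\mathbb F_n$, $n\ge1$, with any polarization $H$. For all large second Chern classes we compute the Donaldson invariant given by the degree of the Uhlenbeck space of $H$-stable $G$-bundles. The answer is a positive integral over piecewise linear paths in the dominant chamber of the affine Lie algebra of $G$. It comes from a version of Braverman's Toda equation in which the parabolic structure lives on a complete curve. We deduce the growth rate of the invariants, and find the constant known in physics as the gluino condensate of $G$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem}
Nekrasov's partition function collects the equivariant volumes of the moduli spaces of instantons on $\RR^4$. It is a local model for Donaldson invariants, which include the volumes of moduli spaces of instantons on compact K\"ahler surfaces. Braverman \cite{B} showed that for every simple group $G$ the local problem is governed by the affine Toda lattice, once a Borel structure is added along a line.

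In this paper we treat the global problem, for every $G$, on $\PP^2$ and on the surfaces $\mathbb F_n$ with $n\ge1$. Let $h$ be the dual Coxeter number. For large $d$ the Uhlenbeck space $M_d$ of $H$-stable $G$-bundles with $c_2=d$ is a projective variety of dimension $D=2hd-\dim G$. It carries the ample Donaldson class $\mu(H)$. We compute
$$\Phi_d(H)=\int_{M_d}\mu(H)^D .$$

\subsection{The answer}
Consider a path in the dominant chamber of $\fg_{\rm aff}$ which is linear except at finitely many breaks. At each break the velocity changes by a simple coroot, and we weight the break by the distance to the corresponding wall. Theorem \ref{main} says that $\Phi_d(H)/D!$ is the normalized total weight of the paths with $hd$ breaks that start and end at two points determined by $H$. The formula is uniform in $G$ and $H$, and it contains no signs.

It also determines the growth of the invariants. Let $a_i$ be the affine comarks and let $2c_i$ be the squared lengths of the simple coroots.

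\begin{Thm}\label{growth}
We have
$$\lim_{d\to\infty}\Big(\frac{(hd)!}{D!}\,\Phi_d(H)\Big)^{1/d}=\kappa_G\Big(\frac{H^2}{2}\Big)^h,\qquad \kappa_G=\prod_i\Big(\frac{c_i}{a_i}\Big)^{a_i}.$$
\end{Thm}

For example, $\kappa_{E_8}=2^{-26}3^{-12}5^{-5}$. The number $h\kappa_G^{1/h}$ is the minimum of the periodic Toda potential $\sum c_iq_i$ on $\{q_i>0,\ \prod q_i^{a_i}=1\}$. The same constant is the gluino condensate computed in \cite{DHK}. Witten's argument \cite{W} suggests that it should control the Gaussian part of the Donaldson series.

\subsection{The idea of the proof}
We put Borel structures on the two disjoint sections of $\mathbb F_n$. This gives an affine zastava space over $\PP^1$, on which theta functions become Laurent polynomials. Taking leading coefficients bounds their number from \emph{above} by a sum over paths.

Next we replace one Borel structure by a framing. The resulting space is projective over an affine variety, and its equivariant volume satisfies a Toda inequality. This bounds the total number of sections from \emph{below} by the same sum. Hence the upper bound is asymptotically sharp term by term. No wall-crossing is needed.

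\subsection{Earlier work}
For $SL(2)$ the invariants of rational surfaces were computed by wall-crossing in \cite{EG,Go}, and were related to Nekrasov's function in \cite{GNY}. Wall-crossing for vector bundles of higher rank is developed in \cite{Mo}. For general $G$ the moduli spaces were constructed in \cite{GS,Ba}, and there are physical predictions \cite{MM}. I know of no earlier computation of $\Phi_d(H)$ outside type $A$. Throughout we use the algebraic definition of the invariants, which goes back to \cite{Li}.

Several ingredients have predecessors. Parabolic bundles entered Donaldson theory in \cite{KM}. Deriving a Toda equation from the class of the boundary of a quasi-map space is the method of \cite{GL,BF}. For zastava coordinates see \cite{BDF}. Our sums have the shape of the fermionic formula \cite{KR}, and our filtration resembles the one behind the monopole formula \cite{BFN}. Leading terms of sections on Hilbert schemes of points were studied in \cite{Ca}.

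\subsection{Organization of the paper}
Section 2 defines the invariants. Section 3 states the main result, and Section 4 illustrates it for $SL(2)$. Sections 5 and 6 prove the upper and the lower bound. Theorem \ref{main} is proved in Section 7 and Theorem \ref{growth} in Section 8.

\section{Donaldson invariants}

\subsection{Notation}\label{notation}
Let $S=\mathbb F_n\to C=\PP^1$ with $n\ge1$. Let $C_0,C_\infty$ be disjoint sections with $C_0^2=-n$ and $C_\infty^2=n$. Let $F$ be the fibre over a fixed point $*\in C$. We take $H=tC_\infty+wF$, where either $t,w$ are positive integers or $(n,t,w)=(1,1,0)$. The last case stands for $\PP^2$: we identify bundles on $\PP^2$ with bundles on $\mathbb F_1$ that are trivial on $C_0$.

For a smooth curve $\Sigma\subset S$ let $\mu(\Sigma)$ be the pull-back to $\Bun_G(S)$ of the ample generator of $\operatorname{Pic}\Bun_G(\Sigma)$. Up to torsion it depends additively on the class of $\Sigma$. All tensor powers below are taken sufficiently divisible, so we ignore torsion. Put $L=\mu(H)$.

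The bundles $\mu(C_0),\mu(C_\infty),\mu(F)$ have sections $\theta_0,\theta_\infty,\theta_F$, which vanish exactly where the $G$-bundle is non-trivial on the corresponding curve. Since $H=tC_0+(nt+w)F$, a monomial in $\theta_0,\theta_F$ maps any given $\mu(\Sigma)$ to a power of $L$.

Let $\fS_d$ be the stack of $G$-bundles on $S$ with $c_2=d$ that are trivial on a general fibre. Let $\fS_d^\circ\subset\fS_d$ be defined by $\theta_0\theta_\infty\neq0$. Let $\fS_d^{ss}$ be the stack of slope-semistable bundles with $c_2=d$ on $(S,H)$, or on $\PP^2$ if $w=0$.

\begin{Lem}\label{stacks}
\begin{enumerate}
\item $\fS_d$ is smooth and irreducible of dimension $D$, and $\fS_d^\circ$ is dense in it.
\item $\fS_d^{ss}$ is smooth over $\Bun_G(C_0)\times\Bun_G(C_\infty)$. The locus $\fS_d^{ss}\setminus\fS_d$ has codimension at least $2$ in it.
\item For a fixed smooth curve $\Sigma$ and large $d$, the map $\fS_d\to\Bun_G(\Sigma)$ is dominant.
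\end{enumerate}
\end{Lem}

\begin{proof}
Restriction to a curve $\Sigma$ is smooth at $E$ if $H^0(\ad E(K_S+\Sigma))=0$. Here $K_S=-C_0-C_\infty-2F$.

For $E\in\fS_d$, restriction to a general fibre gives this vanishing for $\Sigma=C_0$ and for $\Sigma=C_\infty$. So $\fS_d$ is smooth and $\fS_d^\circ$ is dense. The latter is the image of the irreducible space $Z^{d\delta}$ of \ref{zastava} below. This proves (1).

For $E\in\fS_d^{ss}$, semistability gives the vanishing for $\Sigma=C_0+C_\infty$ and for a union of two fibres. This proves (2).

For (3) it suffices to show, for any line bundle $Q$, that the generic value of $h^0(\ad E\otimes Q)$ on $\fS_d$ decreases strictly with $d$ until it is zero, and then stays zero. Take a general $E\in\fS_d$ and a general point $p$. The bundle $E$ is trivial near the fibre through $p$. Glue in along this fibre a one-instanton bundle shrinking to $p$.

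We get a family in $\fS_{d+1}$ whose adjoint bundles degenerate to a subsheaf of $\ad E$ of positive colength at $p$. The image of this subsheaf in $\ad E|_p=\fg$ is a proper subspace. We may conjugate the instanton by $G$, and the conjugates of this subspace have zero intersection. So we can exclude any given section that is non-zero at $p$. Semicontinuity finishes the proof.
\end{proof}

\subsection{The Uhlenbeck space}
We recall three facts from \cite{Li} and \cite[\S8.2]{HL}. Slope-semistable sheaves with fixed invariants map to a projective scheme $M^{\mu ss}$, on which the determinant bundle attached to $H$ is ample. The image of a sheaf records the double dual of its Jordan--H\"older graded sheaf and the cycle of singularities. A power of the ample bundle is generated by theta functions of restrictions to general curves in $|aH|$, $a\gg0$.

Let $d$ be large. By Lemma \ref{stacks}(3) the adjoint bundle of a general $E\in\fS_d$ is stable on a curve in $|aH|$. Hence it is stable, and the automorphism group of $E$ is the centre of $G$. The map $E\mapsto\ad E$ is injective on tangent spaces.

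We define $M_d$ to be the normalization, in the function field of $\fS_d$, of the closure of the image of this map in $M^{\mu ss}$. Then $L$ is an ample $\mathbb Q$-line bundle on $M_d$. We set $\Phi_d(H)=L^D$.

\begin{Prop}\label{sections}
For large $d$ we have $H^0(M_d,L^k)=H^0(\fS_d^{ss},L^k)$, and these sections are regular on $\fS_d$.
\end{Prop}

\begin{proof}
Theta functions coming from curves are regular on the stack of all bundles. Every section on $M_d$ is integral over the algebra they generate. It is therefore regular on the normal stacks $\fS_d$ and $\fS_d^{ss}$.

Conversely, consider the local ring of a prime divisor of $M_d$. By semistable reduction \cite{GS,Ba}, after a finite base change the generic bundle extends away from finitely many points of the special fibre, and the special fibre extends to a semistable $G$-bundle $E'$. If no singular point is needed, sections on $\fS_d^{ss}$ are regular along the divisor. We show that this is always the case.

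Each singular point absorbs a positive integer charge (see the introduction to \cite{BFG}). So if there are any, then $c_2(E')=d-m$ with $m\ge1$, and there are at most $m$ of them. The divisor then has dimension at most $e(d-m)+2m$, where $e(d')$ is the dimension of the image of $\fS^{ss}_{d'}$ in the corresponding $M^{\mu ss}$.

Always $e(d')\le 2hd'$, since $h^0(\ad E')\le\dim G$. For $d'$ beyond a fixed bound, $e(d')=2hd'-\dim G$. As $h\ge2$, we get $e(d-m)+2m\le D-2$ for large $d$, a contradiction.
\end{proof}

\section{The main result}

\subsection{Affine root data}
Let $I=\{0,\dots,r\}$. Denote by $\alpha_i$, $\check\alpha_i$ and $\Lambda_i$ the simple coroots, simple roots and fundamental weights of $\fg_{\rm aff}$. Let $\delta=\sum a_i\alpha_i$ be the minimal imaginary coroot, so that $a_0=1$ and $\sum a_i=h$. Normalize the invariant form by $(\alpha_0,\alpha_0)=2$, and put
$$b_{ij}=(\alpha_i,\alpha_j),\qquad c_i=b_{ii}/2,\qquad A_{ij}=\langle\alpha_i,\check\alpha_j\rangle=b_{ij}/c_j .$$

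We regard a weight $\lam$ modulo the imaginary root as the vector of its values $\lam_i=\langle\alpha_i,\lam\rangle$ in $\RR^I$. Its level is $\sum a_i\lam_i$ and its finite part is $\bar\lam=(\lam_1,\dots,\lam_r)$. Put
$$\beta_i=c_i\check\alpha_i=(b_{ij})_{j\in I},\qquad \hat\rho=(1,\dots,1),$$
and let $\rho$ be the finite part of $\hat\rho$. Note that $\sum a_i\beta_i=0$.

Let $N_+$ be the number of positive roots of $G$. For dominant $\nu\in\RR^r$ let $\Delta(\nu)=\prod_{\alpha>0}\langle\alpha,\nu\rangle/\langle\alpha,\rho\rangle$, and put $\Delta(\nu)=0$ otherwise. We write $V_\nu$ for the irreducible $G$-module of highest weight $\nu$, and $|\nu|=\max_j|\nu_j|$. The measure $d\nu$ gives the root lattice covolume one.

\subsection{Paths}\label{paths}
Let $\gamma=\sum k_i\alpha_i$ with integers $k_i\ge0$, and let $N=\sum k_i$. A \emph{path of type $\gamma$ starting at $\lam$} is given by a word $(i_1,\dots,i_N)$ containing each colour $i$ exactly $k_i$ times, and by times $0\le\tau_1\le\dots\le\tau_N$. It is the function
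\begin{equation}\label{path}
\lam(\tau)=\lam+\tau u-\sum_{l=1}^N\min(\tau,\tau_l)\,\beta_{i_l},\qquad u=n\Lambda_0 .
\end{equation}
For $\tau\ge\tau_N$ its finite part is a constant $\nu$, which we call the \emph{endpoint}. Its \emph{energy} is $\mathsf e=\sum_{i_l=0}\tau_l$. On the set of paths we put the measure
$$P_\gamma^\lam=\sum_{(i_1,\dots,i_N)}\ \prod_{l=1}^N c_{i_l}\,\lam_{i_l}(\tau_l)_+\,d\tau_l ,\qquad x_+=\max(x,0).$$

The function $\lam_i(\tau)$ is concave between breaks of colour $i$. Consequently, if $\lam$ and $\nu$ are dominant, a path of non-zero weight stays in the dominant chamber.

Let $\Omega=[1,2]^r$, and define
$$W_d(\eps)=P_{d\delta}^{\,w\Lambda_0+\eps\hat\rho}\,\{\tau_N\le t,\ \nu\in\eps\Omega\}.$$
This is a finite sum of integrals of polynomials over polytopes. It is continuous in $\eps>0$, and polynomial for small $\eps$.

\begin{Thm}\label{main}
There are constants $d_0$ and $K$, depending only on $G,S,H$, such that for $d\ge d_0$ and $0<\eps<1/K$
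$$(1-K\eps)^D\,\frac{\Phi_d(H)}{D!}\ \le\ \frac{W_d(\eps)}{\eps^{\dim G}\int_\Omega\Delta\,d\nu}\ \le\ (1+K\eps)^D\,\frac{\Phi_d(H)}{D!}.$$
In particular,
$$\Phi_d(H)=\frac{D!}{\int_\Omega\Delta\,d\nu}\ \lim_{\eps\to0}\ \eps^{-\dim G}\,W_d(\eps).$$
\end{Thm}

\section{Example: $G=SL(2)$}

This section is a check and is not used in the proofs. Take the surface to be $\PP^2$. To leading order in $\eps$ the first break has colour $1$ and weight $\eps$. After it the path moves in the cone $0\le\nu\le t$, where $t$ now denotes time and $\nu=\lam_1(t)$.

Let $V_{d,l}(t,\nu)$ be the limiting density of paths with $d$ breaks of colour $0$ and $d+l$ breaks of colour $1$, normalized by $V_{0,1}=1$. It is zero if $d<0$ or $d+l\le0$. Removing the last break gives
$$(\partial_t+2l\,\partial_\nu)V_{d,l}=\nu\,V_{d,l-1}+(t-\nu)\,V_{d-1,l+1}.$$
Apart from $V_{0,1}$, the function $V_{d,l}$ vanishes at $\nu=0$ if $l>0$, and at $\nu=t$ if $l\le0$. The formula of Theorem \ref{main} becomes $\Phi_d=(4d-4)!\,V_{d,-1}(1,0)$.

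One finds $V_{1,0}=(t-\nu)^2/2$ and $V_{2,-1}=(t-\nu)^4/24$. Continuing, we obtain
$$\Phi_2=1,\qquad\Phi_3=3,\qquad\Phi_4=54 .$$
These are the classical Donaldson numbers of the plane (cf. \cite{EG}).

\section{Zastava spaces and the upper bound}

\subsection{The stack $\fB$}
Let $\cG$ be Kashiwara's affine flag scheme. It classifies $G$-bundles on $\PP^1$ with a flag at $0$ and a formal trivialization at $\infty$. Let $\fB$ be its quotient by the Iwahori subgroup at $\infty$ and by loop rotation. Thus a $G$-bundle on $S$ with Borel reductions along $C_0$ and $C_\infty$ defines a map $C\to\fB$.

We use the following standard facts. The stack $\fB$ is smooth. Its points are indexed by the affine Weyl group, and their stabilizers are extensions of $\hat T=T\times\CC^*$ by unipotent groups. The two flags define $\hat T$-bundles $\mathcal F_0,\mathcal F_\infty$ on $\fB$, and each of them identifies the open point with $B\hat T$. The complement of the open point is a union of prime divisors $\fD_i$, $i\in I$. Here $\fD_0$ is the locus of non-trivial bundles.

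Passing to the $i$-th minimal parahoric structure at $0$ or at $\infty$ gives two $\PP^1$-fibrations on $\fB$. Let $N_i^0,N_i^\infty$ be their relative tangent bundles. The open substack $\{1,s_i\}$ is the quotient of $\PP^1\times\PP^1$ by the Levi subgroup of semisimple rank one, and $\fD_i$ is the diagonal in it. Restricting to the open point and to the fibres gives
\begin{equation}\label{linear}
N_j^0\otimes N_j^\infty\simeq\cO\Big(\sum_iA_{ij}\fD_i\Big).
\end{equation}

In $H^4(\fB,\mathbb Q)$ we have
\begin{equation}\label{quadratic}
\frac12\sum_{i,j}b_{ij}[\fD_i][\fD_j]=\sum_jc_j[\fD_j]\,c_1(N_j^\infty).
\end{equation}
Indeed, the cohomology of $\fB$ embeds in that of its points. At the point $\sigma$, as functions of $a\in\operatorname{Lie}\hat T$, we have $c_1(N_j^\infty)=\check\alpha_j(a)$ and $\sum[\fD_i]\alpha_i=a-\sigma^{-1}a$. So \eqref{quadratic} says that $\sigma$ preserves the invariant form.

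\subsection{Zastava spaces}\label{zastava}
Let $\fZ^{\gamma,u}$ be the stack of maps $\phi:C\to\fB$ such that the generic point goes to the open point, the divisor $D_i=\phi^*\fD_i$ has degree $k_i$, and $c_j\deg\phi^*N_j^\infty=u_j$. Fixing the bundle $\phi^*\mathcal F_\infty$ gives a $\hat T$-torsor $Z^{\gamma,u}$ over it. We omit $u$ when $u=n\Lambda_0$. This is the case of bundles on $S$ whose reduction along $C_\infty$ has degree zero.

Away from the $D_i$, the map $\phi$ is just a $\hat T$-bundle. So maps can be cut and glued there. In particular, the part of $Z^{\gamma,u}$ where the $D_i$ avoid a given point is isomorphic to the space of based maps $\PP^1\to\cG$ of degree $\gamma$. Hence $Z^{\gamma,u}$ is smooth and irreducible of dimension $2N$ \cite{BFG}.

Call $\phi$ \emph{general} if $\sum D_i$ consists of $N$ distinct points $z_l$. Near a point $z_l$ of colour $i$, the map $\phi$ is a pair of sections of a $\PP^1$-bundle crossing transversally. The inverse of the derivative of their difference is a non-zero vector
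$$y_l\in T_{z_l}C\otimes(N_i^\infty)^{-1}.$$
By gluing and the case of $SL(2)$, the pairs $(z_l,y_l)$, taken up to permutation, are coordinates on the general part of $Z^{\gamma,u}$. In the same way we get $y_l^0\in T_{z_l}C\otimes(N_i^0)^{-1}$. Under \eqref{linear} it is a constant multiple of $y_l^{-1}$.

For $\lam,m\in\ZZ^I$ let $\cL(\lam,m)$ be the line bundle on $\fZ^{\gamma,u}$ obtained by evaluating
$$\cO\Big(\sum\lam_i\fD_i\Big)\otimes\bigotimes_j(N_j^\infty)^{-m_j}$$
at $\phi(*)$. A section of it is a Laurent polynomial in the $y_l$, homogeneous of degree $m_j$ in the variables of colour $j$. If a variable of colour $j$ occurs with exponent $q$, we call $q/c_j$ a \emph{time of colour $j$} of the section.

\begin{Lem}\label{peel}
Let $s$ be a section of $\cL(\lam,m)$ on $\fZ^{\gamma,u}$ in which a variable $y$ of colour $i$ has exponents at most $q$. Then the coefficient of $y^q$ is a regular section of $\cL(\lam,m-qe_i)\boxtimes\cO(g)$ on $\fZ^{\gamma-\alpha_i,u-\beta_i}\times C$. Here $e_i$ is the $i$-th basis vector and
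$$g=\lam_i-\sum_jA_{ij}m_j+q\,u_i/c_i .$$
\end{Lem}

\begin{proof}
Let $(\phi',x)$ vary in a small analytic neighbourhood of an arbitrary point of $\fZ^{\gamma-\alpha_i,u-\beta_i}\times C$. Choose a disc $V\ni x$, with coordinate $z$, whose boundary avoids the divisors of $\phi'$.

Pull back the $i$-th fibration at $\infty$ to $V$, and trivialize it so that $\phi'$ is the section $\xi=0$. For small $\zeta\ne0$ replace this section by
$$\xi=\zeta/(z-x).$$
This does not change $\mathcal F_0$, and near the boundary of $V$ the new map still lands in the open point. We glue it to $\phi'$ outside $V$ by means of $\mathcal F_0$. We call the resulting family $\phi_\zeta$ the \emph{smoothing at $\infty$}.

On $V\times\PP^1$ the divisor $\fD_i$ has an equation $Q(z)+R(z)\xi=0$. So $D_i(\phi_\zeta)$ is given by $(z-x)Q+\zeta R=0$, and the other $D_j$ do not change. By \eqref{linear}, $\phi_\zeta^*N_j^\infty$ extends to $\zeta=0$ as $\phi'^*N_j^\infty(A_{ij}x)$. Thus $\phi_\zeta\in\fZ^{\gamma,u}$, and $\cL(\lam,m)$ extends to $\zeta=0$ as
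$$\cL(\lam,m)\boxtimes\cO\Big(\lam_i-\sum_jA_{ij}m_j\Big).$$

Being a residue, $\zeta$ is a vector in the line $\Theta=\phi'^*N_i^\infty|_x\otimes T_xC$. Suppose that $\phi'$ is general and that $x$ is not among its points $z_l$. At the new crossing point, computing in the coordinate $1/\xi$ gives $y^0\sim\zeta$, up to a universal constant. Hence $y\sim\zeta^{-1}$. The other coordinates tend to those of $\phi'$.

So for such $(\phi',x)$ the expression $\zeta^qs(\phi_\zeta)$ is holomorphic at $\zeta=0$, and its value there is the required coefficient. The Laurent coefficients of $s(\phi_\zeta)$ in $\zeta$ are holomorphic in all $(\phi',x)$. The coefficient is therefore a regular section of the last displayed bundle tensored with $\Theta^q$. It remains to note that $\Theta$ has degree $(u_i-b_{ii})/c_i+2=u_i/c_i$ in $x$.
\end{proof}

Interchanging $0$ and $\infty$ gives the \emph{smoothing at $0$}, along which $y\sim\zeta$.

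\subsection{Counting}
Let $\Gamma(\lam,m;t)\subset H^0(\fZ^\gamma,\cL(\lam,m))$ be the space of sections whose times all lie in $[0,t]$. We allow $t=\infty$.

A \emph{lattice path of weight $m$} is a path of type $\gamma$ with $c_{i_l}\tau_l\in\ZZ$ and $\sum_{i_l=j}c_j\tau_l=m_j$. Its energy is $m_0$, and its endpoint $\nu(m)$ is the finite part of $\lam-\sum m_j\check\alpha_j$. For an interval $J$, let $p(\lam,m;J)$ be the sum of $\prod_l(\lam_{i_l}(\tau_l)+1)_+$ over the lattice paths of weight $m$ with $\tau_N\in J$.

\begin{Prop}\label{upper}
We have
$$\dim\Gamma(\lam,m;t)\le p(\lam,m;[0,t]),\qquad \dim\frac{\Gamma(\lam,m;\infty)}{\Gamma(\lam,m;t)}\le p(\lam,m;(t,\infty)).$$
\end{Prop}

\begin{proof}
We allow any $u$ in \eqref{path} and argue by induction on $N$. The case $N=0$ is clear.

Filter the sections by their largest time $\tau$, and then by the colour $i$ in which it is attained. By Lemma \ref{peel}, a graded piece embeds in the tensor product of $H^0(C,\cO(g))$ with the space of sections of $\cL(\lam,m-c_i\tau e_i)$ on $\fZ^{\gamma-\alpha_i,u-\beta_i}$ with times in $[0,\tau]$.

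For every path of weight $m$ with last break $(i,\tau)$ we have $g=\lam_i(\tau)$. Deleting this break and replacing $u$ by $u-\beta_i$ leaves the path unchanged before time $\tau$. This gives the induction step.
\end{proof}

\begin{Cor}\label{zero}
Let $\gamma=d\delta$ with $d>0$, and let $s$ be a section of $\cL(\lam,m)$ on $\fZ^\gamma$. If its times of non-zero colours lie in $[T',T]$, then its times of colour $0$ lie in $[T'-|\bar\lam|,\ T+|\nu(m)|]$.
\end{Cor}

\begin{proof}
Let $s\neq0$. Repeated use of Lemma \ref{peel} gives a path, possibly with negative times, such that all $\lam_{i_l}(\tau_l)\ge0$ and $\tau_N$ is the largest time of $s$.

Choose $j$ with $b_{0j}<0$. After the last break of colour $j$, the function $\lam_j(\tau)$ is concave and eventually constant, hence non-decreasing. Therefore
$$0\le\lam_j(T)=\nu(m)_j+b_{0j}\sum_{\tau_l>T}(\tau_l-T).$$
This gives the upper bound. Interchanging $0$ and $\infty$ inverts the $y_l$ and reverses the paths, which gives the lower bound.
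\end{proof}

\section{The Toda equation and the lower bound}

\subsection{Framed bundles}\label{framed}
Consider $G$-bundles on $S$ with a Borel reduction on $C_0$ and a trivialization on $C_\infty$. The trivialization gives a constant flag on $C_\infty$. Let $\cM^\gamma$ be the open part of this moduli space where the resulting map $C\to\fB$ lies in $\fZ^\gamma$. It is a torsor over $Z^\gamma$ under a maximal unipotent subgroup $U\subset G$. We partially compactify it by means of two maps.

\emph{Pl\"ucker vectors.} Let $\mathbb A$ classify $G$-bundles on the formal neighbourhood of $C_\infty$ that are trivialized on $C_\infty$. These are torsors under a pro-unipotent group scheme on $C$ with graded pieces $\fg\otimes\cO(-nl)$, $l\ge1$. The pieces have no sections. So $\mathbb A\simeq\prod_l\fg\otimes H^1(\cO(-nl))$ is a fine moduli space.

The scheme $\cG$ is closed in the product of the projectivized duals of the fundamental modules \cite[\S2]{BFG}, and $\fD_i$ is cut out by the extremal coordinate. Twisting these modules by the universal torsor gives pro-vector bundles $\mathcal W_i$ on $\mathbb A\times C$. Their graded pieces are sums of copies of $\cO(-nl)$, $l\ge0$.

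Let $Y^\gamma\to\mathbb A$ classify tuples of non-zero maps $\cO(-k_i)\to\mathcal W_i$, each up to a scalar. Such a map is determined by its truncation to $nl\le k_i$, and extending a truncated map is a closed condition. So $Y^\gamma$ is closed in a product of projective bundles over $\mathbb A$. It carries line bundles $\cO(\lam)$, which are relatively ample if all $\lam_i>0$. We have an injective map $\cM^\gamma\to Y^\gamma$.

\emph{The Uhlenbeck point.} We have $S\setminus C_0=(\PP^2\setminus0)/\mu_n$. Pull back $\ad E$ to $\PP^2\setminus0$ and extend it to a framed vector bundle on $\PP^2$. This gives a point of the Uhlenbeck space $\cU$ of framed bundles of rank $\dim G$ and of a fixed large charge, with the missing charge placed at $0$. Recall that $\cU$ is the affinization of the Gieseker space of framed sheaves, and that scaling contracts it to a point \cite{Na}.

The reflexive extension of a one-parameter family of bundles on $\PP^2\setminus0$ has a torsion-free special fibre, singular only at $0$. So our map commutes with specialization. By Zariski's main theorem it is a morphism $\cM^\gamma\to\cU$.

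Let $\mathbb A'$ be the analogue of $\mathbb A$ for $GL(\fg)$ and $\PP^2$. The Gieseker space maps to $\mathbb A'$, and hence so does $\cU$. The map $\mathbb A\to\mathbb A'$ is a closed embedding, because it is a map of positively graded affine spaces that is injective on tangent spaces at the origin.

We define $X^\gamma$ to be the normalization of the closure of $\cM^\gamma$ in $\cU\times_{\mathbb A'}Y^\gamma$. It is a variety of dimension $2N+N_+$, projective over $\cU$, with an action of $G\times\CC^*$. For example, $X^0=G/B$.

\subsection{The boundary}\label{boundary}
Suppose $k_i>0$. Multiplying the $i$-th Pl\"ucker vector by the equation of $x\in C$ defines a map
$$X^{\gamma-\alpha_i}\times C\to\cU\times_{\mathbb A'}Y^\gamma .$$
It is proper and birational onto its image, and it pulls $\cO(\lam)$ back to $\cO(\lam)\boxtimes\cO(\lam_i)$.

The smoothing of $(\phi',x)$ at $0$ converges to the image of $(\phi',x)$. Indeed, the underlying parahoric bundles form a family including $\zeta=0$, and hence so do the bundles on $S\setminus C_0$. Over $V$ the $i$-th Pl\"ucker vector $v$ is replaced by $(z-x)v+\zeta v'$, and the others do not change.

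This has two consequences. First, some prime divisor $\partial_i\subset X^\gamma$ lies over the image. Second, sections of $\cO(\lam)$ on $X^\gamma$ stay bounded as $y_l\to0$. Thus
$$H^0(X^\gamma,\cO(\lam))^U=\bigoplus_mR(\lam,m),\qquad R(\lam,m)\subset\Gamma(\lam,m;\infty).$$
A vector of $R(\lam,m)$ has highest weight $\nu(m)$ for $G$ and degree $m_0$ for $\CC^*$.

\subsection{Equivariant volumes}
We use $\CC^*$-equivariant integration as in \cite[\S2]{B}. Normalize the equivariant parameter $\hbar$ so that a function of degree $e$ vanishes on a divisor of class $e\hbar$. Let $X'\subset X^\gamma$ be a closed invariant subvariety, and let all $\lam_i$ be positive and rational. Equivariant Riemann--Roch and Serre vanishing give
\begin{equation}\label{RR}
\int_{X'}e^{c_1(\cO(\lam))}\Big|_{\hbar=1}=\lim_{k\to\infty}k^{-\dim X'}\sum_e\exp(-e/k)\dim H^0(X',\cO(k\lam))_e .
\end{equation}
The left side is an analytic function of $\lam$, so it is non-negative for all real dominant $\lam$. For $X'=X^\gamma$ we denote it by $J_\gamma(\lam)$. In particular $J_0(\lam)=\Delta(\bar\lam)$.

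\begin{Prop}\label{toda}
Let $v=n\Lambda_0-\sum k_i\beta_i$, and let $\partial_v$ be the derivative in the direction $v$. For dominant $\lam$,
$$(k_0-\partial_v)J_\gamma(\lam)\ \ge\sum_{i:\,k_i>0}c_i\lam_i\,J_{\gamma-\alpha_i}(\lam).$$
\end{Prop}

\begin{proof}
Let $\mathcal C$ be the normalized blow-up of $X^\gamma\times C$ along the base ideals of the Pl\"ucker vectors. Let $E_i$ be the resulting Cartier divisors. The base loci are finite over $X^\gamma$ and do not dominate it, so the $E_i$ are exceptional.

We obtain a map $\mathcal C/\CC^*\to\fB$. Let $[*]$ be the class of a point of $C$. Under this map
$$[\fD_i]\mapsto c_1(\cO(\Lambda_i))+k_i[*]-E_i,\qquad c_1(N_j^\infty)\mapsto\delta_{j0}\,(n[*]-\hbar).$$
The sign of $\hbar$ comes from the fact that a coordinate $y\in TC\otimes(N_0^\infty)^{-1}$ has degree one.

Push \eqref{quadratic} forward along $\pi:\mathcal C\to X^\gamma$. The terms linear in the $E_i$ vanish, and we get
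$$k_0\hbar-c_1(\cO(v))=-\frac12\sum_{i,j}b_{ij}\,\pi_*(E_iE_j).$$

The right side is a combination of invariant prime divisors. The coefficient of each of them is computed on the surface obtained by localizing $X^\gamma$ at its generic point. There the matrix $(-E_i\cdot E_j)$ is positive semidefinite, because the $E_i$ are exceptional. The matrix $(b_{ij})$ is also positive semidefinite. So all coefficients are non-negative.

Over the generic point of $\partial_i$ we have $E_i\ne0$ and $E_j=0$ for $j\ne i$. So the coefficient of $\partial_i$ is at least $c_i$. Now multiply by $e^{c_1(\cO(\lam))}$, integrate, and use \ref{boundary}.
\end{proof}

\begin{Thm}\label{sharp}
Let all $\lam_i$ be positive and rational.
\begin{enumerate}
\item We have $J_\gamma(\lam)=\int\exp(-\mathsf e)\,\Delta(\nu)\,dP_\gamma^\lam$.
\item Let $\gamma=d\delta$ with $d>0$, and let $\Omega'$ be a compact box in the open dominant chamber of $G$. Then both
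$$\sum_{\nu(m)\in k\Omega'}\dim\Gamma(k\lam,m;kt)\quad\text{and}\quad\sum_{\nu(m)\in k\Omega'}\dim\big(R(k\lam,m)\cap\Gamma(k\lam,m;kt)\big)$$
are equal to $k^{2N}P_\gamma^\lam\{\tau_N\le t,\ \nu\in\Omega'\}+o(k^{2N})$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $[0,\tau_*]$ be the interval on which $\lam+\tau v$ is dominant. Integrate Proposition \ref{toda} along it and drop the non-negative boundary term. We get
$$J_\gamma(\lam)\ge\int_0^{\tau_*}e^{-k_0\tau}\sum_ic_i(\lam+\tau v)_i\,J_{\gamma-\alpha_i}(\lam+\tau v)\,d\tau .$$
The vector $v$ is the initial velocity of \eqref{path}. So this is the decomposition of a path at its first break. Induction, together with the dominance remark in \ref{paths}, gives the inequality $\ge$ in (1).

Put $\sigma_k(m)=p(k\lam,m;[0,\infty))-\dim R(k\lam,m)$. This is non-negative by Proposition \ref{upper}. By \eqref{RR} and convergence of Riemann sums,
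$$k^{-2N-N_+}\sum_{\nu(m)\ \rm dominant}e^{-m_0/k}\,\dim V_{\nu(m)}\ \sigma_k(m)\ \longrightarrow\ \int\exp(-\mathsf e)\Delta(\nu)\,dP_\gamma^\lam-J_\gamma(\lam).$$
The convergence is dominated, because dominance of $\nu$ bounds all the times by a multiple of $1+\mathsf e$. The left side is non-negative and the limit is non-positive. So the limit is zero, which proves (1).

In (2) only weights with $m_0\le k\,k_0t$ occur. For these, $e^{-m_0/k}\dim V_{\nu(m)}$ is bounded below by a positive multiple of $k^{N_+}$. So the sum of $\sigma_k(m)$ over them is $o(k^{2N})$. By Proposition \ref{upper}, both dimensions in (2) lie between $p(k\lam,m;[0,kt])-\sigma_k(m)$ and $p(k\lam,m;[0,kt])$. Riemann sums finish the proof.
\end{proof}

Part (1) shows that Proposition \ref{toda} is in fact an equality. This is the counterpart, for a complete curve, of the non-stationary Toda equation of \cite{B}.

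\section{Proof of Theorem \ref{main}}

\subsection{Comparison of line bundles}
Let $\gamma=d\delta$. The stack $Z^{d\delta}/T$ classifies bundles in $\fS_d^\circ$ with constant flags on $C_0$ and $C_\infty$ that are opposite on a general fibre. It is a dense open part of the $(G/B)^2$-bundle over $\fS_d^\circ$ formed by the flags at $p_0=F\cap C_0$ and $p_\infty=F\cap C_\infty$.

Let $P^0(\eta)$ and $P^\infty(\nu)$ be the line bundles attached to these flags. They are labelled by their degrees on the $\PP^1$-fibrations of non-zero colours. Comparing degrees on all the fibrations of $\fB$ gives, on $Z^{d\delta}/T$,
\begin{equation}\label{identify}
\cL(\lam,m)=\mu(F)^{\sum a_i\lam_i}\otimes P^0(\bar\lam)\otimes P^\infty(\nu(m)).
\end{equation}

Let $\eta,\nu$ be dominant weights with $\eta-\nu$ in the root lattice. Let $\cV_{\eta,\nu}$ be the direct image of $P^0(\eta)\otimes P^\infty(\nu)$ on $\Bun_G(S)$. It has rank $\dim V_\eta\dim V_\nu$, and the centre of $G$ acts trivially on it.

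Below, $K_1,K_2$ denote constants independent of $d$, $\eta$ and $\nu$.

\begin{Lem}\label{frames}
For large $d$, each of the bundles $\cV_{\eta,\nu}$ and $\cV_{\eta,\nu}^*$, after tensoring with $L^{K_1(|\eta|+|\nu|)}$, has sections on $\Bun_G(S)$ that form a basis at the generic point of $\fS_d$.
\end{Lem}

\begin{proof}
Fix a smooth curve $\Sigma$ of large genus through $p_0$ and $p_\infty$. The bundles in question come from $\Bun_G(\Sigma)$. They descend to the moduli space of regularly stable bundles, whose complement in the stack has codimension at least $2$ \cite{Fa}. After twisting by a power of the ample generator they are therefore generically generated by global sections.

The semigroup of pairs $(\eta,\nu)$ is finitely generated, and Cartan products are surjective. So a power linear in $|\eta|+|\nu|$ suffices. Now use Lemma \ref{stacks}(3) and \ref{notation}.
\end{proof}

\begin{Lem}\label{theta}
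Let $i\neq0$. The $G$-bundles of the smoothing at $\infty$ of a general point of $\fZ^{d\delta-\alpha_i,n\Lambda_0-\beta_i}\times C$ extend to $\zeta=0$ within $\fS_d$. There $\theta_\infty$ vanishes to order $c_i$, while $\theta_0$ and $\theta_F$ do not vanish. The same holds with $0$ and $\infty$ interchanged.
\end{Lem}

\begin{proof}
Over $V$ only the flag changes, and the gluing is holomorphic in $\zeta$. So only the order of $\theta_\infty$ needs an argument.

On $C_\infty$ the family reduces to the $i$-th minimal parabolic subgroup. Its Levi bundle comes from a family $\mathcal E$ of $SL(2)$-bundles. The flag is given by a section of $\mathcal E$, locally equal to $(z-x,\zeta)$, with a single simple zero. Hence the first direct image of $\mathcal E(-1)$ on the $\zeta$-disc has length one. Finally, the root subgroup $SL(2)\subset G$ has Dynkin index $c_i$.
\end{proof}

Put $f=\theta_0\theta_\infty^{-1}\theta_F^n$. This is a regular function on $Z^{d\delta}/T$. By Lemma \ref{theta} and Corollary \ref{zero}, all its times are equal to $1$.

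From now on let $\eps$ be small and rational, and put $\lam=w\Lambda_0+\eps\hat\rho$ and $\eta=k\eps\rho$. Let $\nu\in k\eps\Omega$ be congruent to $\eta$ modulo the root lattice. Put
$$\Gamma_\nu=\bigoplus_{\nu(m)=\nu}\Gamma(k\lam,m;kt),\qquad R_\nu=\Gamma_\nu\cap\bigoplus_m R(k\lam,m).$$

\subsection{The first inequality}
We claim that for a suitable $K$
\begin{equation}\label{first}
\dim\Gamma_\nu\ge\dim V_\eta\,\dim V_\nu\ h^0(M_d,L^{k(1-K\eps)}).
\end{equation}
Let $k'=(1-3\eps)k$. By Proposition \ref{sections} and Lemma \ref{frames}, the right side is at most $h^0(\fS_d,\cV_{\eta,\nu}\otimes L^{k'})$. Let $s$ be such a section.

The section $\theta_\infty^{-k't}s$ is regular on $Z^{d\delta}/T$. By Lemma \ref{theta}, its times of non-zero colours lie in $[0,k't]$. By Corollary \ref{zero}, all its times lie in $[-k\eps,\,k't+2k\eps]$.

Multiply it by $f^{k\eps}$, and by the power of $\theta_F$ that raises the level to $k(w+\eps h)$. By \eqref{identify} the result lies in $\Gamma_\nu$. This map is injective, which proves \eqref{first}.

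\subsection{The second inequality}
We claim that for a suitable $K$
\begin{equation}\label{second}
\dim R_\nu\le\dim V_\eta\,\dim V_\nu\ h^0(M_d,L^{k(1+K\eps)}).
\end{equation}
The $G$-translates of $\cM^{d\delta}$ cover all framed bundles in $\fS_d^\circ$ with a constant flag on $C_0$. So an element $s\in R_\nu$ is a regular section of $\cV_{\eta,\nu}\otimes\mu(F)^{k(w+\eps h)}$ on $\fS_d^\circ$. We must bound its poles in $\fS_d^{ss}$ along $\theta_\infty=0$ and $\theta_0=0$.

Choose $i\ne0$ with $c_i=1$. The bundles on $\PP^1$ of splitting type $0$ or $\alpha_i$ form an open substack of $\Bun_G(\PP^1)$, whose complement has codimension at least $2$. Over this substack consider the stack $\mathfrak Y$ of Drinfeld Borel reductions of degree zero with at most one defect. We require the defect to be simple, of colour $i$, and away from $*$.

The stack $\mathfrak Y$ is smooth \cite{BFGM}. Evaluation at $*$ maps it birationally to the flag bundle, and its defect divisor dominates the theta divisor.

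A non-zero section of degree $\nu$ on $G/B$ has multiplicity $O(|\nu|)$ at every point. By Izumi's inequality \cite{Iz}, a fixed divisorial valuation is bounded by a constant times the multiplicity at its centre. Hence a section of $P^\infty(\nu)$ that is regular on $\mathfrak Y$ has a pole of order at most $K_2|\nu|$ along the theta divisor of the flag bundle. This is an inclusion of direct image sheaves, so it persists under smooth base change.

Apply this to restriction to $C_\infty$, using Lemma \ref{stacks}(2). The general points of the pulled-back defect divisor are the pairs $(\phi',x)$ of Lemma \ref{theta}, and the smoothings pass through them. The section $\theta_\infty^{kt}s$ is bounded along these smoothings, because the times of $s$ are at most $kt$. So its pole along $\theta_\infty=0$ has order at most $K_2|\nu|$.

In the same way, since the times of $s$ are non-negative, its pole along $\theta_0=0$ has order at most $K_2|\eta|$. By Lemma \ref{stacks}(2) there are no other divisors to consider.

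Multiply $\theta_\infty^{kt}s$ by a monomial in the $\theta$'s of degree $O(k\eps)$, and pair it with the sections of the dual bundle given by Lemma \ref{frames}. This embeds $R_\nu$ in a sum of $\dim V_\eta\dim V_\nu$ copies of $H^0(\fS_d^{ss},L^{k(1+K\eps)})$. Proposition \ref{sections} now gives \eqref{second}.

\subsection{End of the proof}
Sum \eqref{first} and \eqref{second} over $\nu$. As $k\to\infty$,
$$\sum_\nu\dim V_\eta\dim V_\nu\sim(k\eps)^{\dim G}\int_\Omega\Delta\,d\nu,\qquad h^0(M_d,L^k)\sim\Phi_d(H)\,\frac{k^D}{D!}.$$
By Theorem \ref{sharp}(2), both $\sum\dim\Gamma_\nu$ and $\sum\dim R_\nu$ equal $k^{2hd}W_d(\eps)+o(k^{2hd})$. Since $D+\dim G=2hd$, this proves Theorem \ref{main} for rational $\eps$. The general case follows by continuity. \qed

\section{Proof of Theorem \ref{growth}}

Fix a small $\eps$ and put $N=hd$. Let $\ell(\tau)=w+\eps h+n\tau$ be the level of $\lam(\tau)$, and let $\mathsf A=\int_0^t\ell=H^2/2+\eps ht$. The constant $K$ in Theorem \ref{main} does not depend on $d$. So it suffices to prove that
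$$\lim_{d\to\infty}\big(N!\,W_d(\eps)\big)^{1/d}=\kappa_G\,\mathsf A^h,$$
and then to let $\eps\to0$. For paths of type $d\delta$, formula \eqref{path} reads
$$\lam(\tau)=\lam+n\tau\Lambda_0+\sum_l(\tau-\tau_l)_+\,\beta_{i_l}.$$

\subsection{The upper estimate}
The weight of a path is $\kappa_G^d\prod_la_{i_l}\lam_{i_l}(\tau_l)$. The point $\lam(\tau_l)$ depends only on the earlier breaks. It is dominant and satisfies $\sum_ia_i\lam_i(\tau_l)=\ell(\tau_l)$. Summing over $i_N,i_{N-1},\dots,i_1$ in turn gives $W_d(\eps)\le\kappa_G^d\mathsf A^N/N!$.

\subsection{The lower estimate}
Fix a small $\sigma>0$ and a large integer $b$. The semigroup generated by the $\beta_i$ is a lattice, because $\sum a_i\beta_i=0$. By piecewise linear approximation there is a strictly dominant path of some type $d_1\delta$, with $\tau_N\le t$ and endpoint $\frac32\eps\rho$, such that
$$\lam_i(\tau)>(1-\sigma)\ell(\tau)/h\qquad\text{for all }i\text{ and }\tau\in[\sigma,t-\sigma].$$
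Call it the skeleton. Adding fewer than $b$ copies of $\delta$ at a single time, we may assume that $d-d_1=qb$ with $q\in\ZZ$. We let the times of the skeleton vary in small fixed intervals.

Divide $[\sigma,t-\sigma]$ into $q$ intervals on which $\ell$ has equal integrals $\mathsf A_\sigma/q$, where $\mathsf A_\sigma=\int_\sigma^{t-\sigma}\ell$. In each interval add $ba_i$ breaks of each colour $i$, at independent uniformly distributed times.

The breaks in one interval change the path by $O(b/q)$. After that interval the change is the constant $-\sum\tau_l\beta_{i_l}$, which has mean zero. By Kolmogorov's inequality the total change tends to zero uniformly in $\tau$, in probability, as $q\to\infty$.

A given path arises from this construction in at most $d^{O(1)}$ ways. Hence for large $d$
$$W_d(\eps)\ \ge\ d^{-O(1)}\Bigg[\prod_i\frac1{(ba_i)!}\Big(\frac{(1-2\sigma)\,c_i\mathsf A_\sigma}{hq}\Big)^{ba_i}\Bigg]^q .$$
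By Stirling's formula,
$$\liminf_{d\to\infty}\big(N!\,W_d(\eps)\big)^{1/d}\ge\kappa_G\big((1-2\sigma)\mathsf A_\sigma\big)^h\,e^{-O(\log b/b)}.$$
Letting $b\to\infty$ and $\sigma\to0$ completes the proof. \qed

\end{document}
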